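\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmalg}{Theorem~\ref{thm:alg}}
\newtheorem*{thmhard}{Theorem~\ref{thm:hard}}
\newtheorem*{thmweight}{Theorem~\ref{thm:weight}}
\newtheorem*{cortri}{Corollary~\ref{cor:tri}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NP}{\mathsf{NP}}

\title{Computing distance in the cut complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

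\begin{document}

\begin{abstract}
We show that distance in the cut complex of a closed orientable surface is computable, and that deciding whether the two cut systems of a Heegaard diagram lie within a given distance is $\NP$-complete. The algorithm also computes distance in the Hatcher--Thurston graph and the Kirby--Thompson length of a trisection diagram.

The main step is to replace any path in the cut complex by one with the same endpoints and edge types whose curves have singly exponential length. This rests on a redrawing theorem for arcs in a planar surface, with a bound that does not depend on the number of arcs.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we give an algorithm that computes exact distances in the \emph{cut complex} of a closed orientable surface $\Sigma$. A vertex of this complex is a cut system, and an edge replaces one curve by a curve that is disjoint from it (type 0) or meets it once (type 1). We write $d$ for the distance, and $d_1$ for the distance using only type 1 edges. Hatcher and Thurston~\cite{HT} introduced the type 1 edges in order to present the mapping class group. Kirby and Thompson~\cite{KT} used lengths of loops with both types of edge to define an invariant of smooth $4$-manifolds. Their work raises the question of whether distance in the cut complex can be computed; see the problems on trisections in~\cite{K3}.

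The answer is yes. Below, a \emph{diagram of size $n$} is a pair of cut systems $\alpha,\beta$ drawn in the $1$-skeleton of a triangulation of $\Sigma$ with $n$ triangles (Definition~\ref{def:diagram}). The surface is part of the input.

\begin{thmalg}
Given a diagram $(T;\alpha,\beta)$, each of the following problems is in $\NP$.
\begin{enumerate}
\item Given a word in $\{0,1\}$, is it the sequence of edge types of a path from $\alpha$ to $\beta$?
\item Given $k$, is $d(\alpha,\beta)\le k$?
\item Given $k$, is $d_1(\alpha,\beta)\le k$?
\end{enumerate}
In particular, both distances, and paths realizing them, are computable.
\end{thmalg}

For the cut complex, the complexity class cannot be improved.

\begin{thmhard}
Deciding whether $d(\alpha,\beta)\le k$ is $\NP$-complete. It is $\NP$-hard already when $\alpha$ and $\beta$ bound disks in the same handlebody.
\end{thmhard}

The obstacle to an algorithm is that the complex is not locally finite. The neighbors of a vertex can be moved by any mapping class of the planar surface complementary to it. In the curve graph, the analogous obstacle was overcome by Leasure~\cite{Leasure} and Shackleton~\cite{Shackleton}, and faster algorithms were given by Birman--Margalit--Menasco~\cite{BMM} and Bell--Webb~\cite{BW}. Related finiteness results are due to Irmer~\cite{Irmer} for geodesics in the pants graph and to Aougab--Biringer--Gaster~\cite{ABG} for finite subgraphs of the curve graph. We prove the following explicit bound. Here $g$ is the genus, and the \emph{weight} of a curve counts its intersections with the edges of the triangulation.

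\begin{thmweight}
Let $(T;\alpha,\beta)$ be a diagram of size $n$, and let $\alpha=v_0,v_1,\ldots,v_k=\beta$ be cut systems with $k\ge1$ and $i(v_{j-1},v_j)\le g$ for all $j$. Then there are cut systems $\alpha=v'_0,v'_1,\ldots,v'_k=\beta$ such that
\begin{enumerate}
\item for each $j$, some orientation-preserving homeomorphism of $\Sigma$ takes $(v_{j-1},v_j)$ to $(v'_{j-1},v'_j)$, and
\item every curve of every $v'_j$ has weight at most $2^{51nk^3}$.
\end{enumerate}
\end{thmweight}

The closest precedent for the proof lies in graph drawing. Schaefer--\v{S}tefankovi\v{c}~\cite{SS} and Pach--T\'oth~\cite{PT} showed that arcs in the plane with prescribed disjoint pairs can be redrawn with a number of crossings exponential in the number of arcs. Schaefer, Sedgwick and \v{S}tefankovi\v{c}~\cite{SSS} deduced that the planar drawing problem is in $\NP$, and proved by way of trace equations that it is decidable on every surface. Their result suggests another route to decidability for us, but it does not supply an exponential bound in positive genus.

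We use the planar argument of~\cite{SS} in the complement of each cut system along the path. Cutting breaks the other curves into a very large number of arcs, so iterating the known bound would be too costly. The new ingredient is Proposition~\ref{prop:planar}, in which the bound depends on the number of disjoint \emph{families} of arcs and not on the number of arcs.

Because edge types can be prescribed, the algorithm applies to the loops of Kirby and Thompson. For a trisection diagram $\D$, let $\LL(\D)$ be the normalized length of the shortest such loop through its three cut systems (Definition~\ref{def:L}).

\begin{cortri}
The length $\LL(\D)$ of a trisection diagram is computable, and computing it is $\NP$-hard.
\end{cortri}

\subsection*{Organization}
The remaining sections are as follows.
\begin{enumerate}[leftmargin=6em]
\item[Section~\ref{sec:prelim}:] We fix definitions, state the algorithms for curves that we use, and bound distance by a polynomial in the size of a diagram.
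\item[Section~\ref{sec:planar}:] We prove the redrawing theorem for planar surfaces.
\item[Section~\ref{sec:paths}:] We apply it along a path to prove Theorem~\ref{thm:weight}, and deduce Theorem~\ref{thm:alg}.
\item[Section~\ref{sec:hard}:] We prove Theorem~\ref{thm:hard} and Corollary~\ref{cor:tri}, and list what remains open.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{The cut complex}
Throughout, $\Sigma$ is a closed, connected, oriented surface of genus $g\ge2$. (In genus one the cut complex is the Farey graph.) Curves are simple and closed, and a \emph{multicurve} is a finite disjoint union of curves. We write $i(\cdot,\cdot)$ for geometric intersection number, summed over components in the case of multicurves. We refer to~\cite{FM} for the bigon criterion and for the standard properties of geodesic representatives.

A \emph{cut system} is a multicurve with $g$ components and connected complement. Equivalently, its $g$ components are linearly independent in $H_1(\Sigma;\Z/2)$. Its complement is a sphere with $2g$ holes.

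\begin{definition}
The vertices of the \emph{cut complex} are the isotopy classes of unordered, unoriented cut systems. Two distinct vertices are adjacent if they share $g-1$ curves and the remaining curves $a,a'$ satisfy $i(a,a')\le1$. The number $i(a,a')$ is the \emph{type} of the edge. The \emph{Hatcher--Thurston graph} is the subgraph formed by the edges of type 1. The path metrics on these two graphs are $d$ and $d_1$.
\end{definition}

\begin{lemma}\label{lem:compare}
We have $d\le d_1\le 2d$.
\end{lemma}

\begin{proof}
Consider a type 0 edge replacing $a$ with $a'$. Cut along the $g-1$ shared curves and cap off with disks. In the resulting torus $a$ and $a'$ are disjoint and essential, so some curve avoiding the caps meets each of them once. Passing through this curve replaces the edge by two edges of type 1.
\end{proof}

\subsection{Diagrams and normal curves}

\begin{definition}\label{def:diagram}
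A \emph{diagram of size $n$} is a triple $(T;\alpha,\beta)$, where $T$ is a simplicial triangulation of $\Sigma$ with $n$ triangles and $\alpha,\beta$ are cut systems contained in its $1$-skeleton. We require $\alpha$ and $\beta$ to be \emph{tight}: a curve of $\alpha$ and a curve of $\beta$ either coincide, or are non-isotopic, transverse and in minimal position.
\end{definition}

Any Heegaard diagram with $N$ crossings yields a diagram of size $O(N+g)$ in polynomial time. One removes bigons, merges parallel curves, and triangulates the complementary regions. By Euler's formula, $T$ has $3n/2$ edges and $n/2+2-2g$ vertices. Hence $T$ has at most $n/2$ vertices, $g\le n/4$, and $n\ge8$.

The \emph{weight} of a curve is the least number of points in which an isotopic curve, disjoint from the vertices of $T$, meets the edges of $T$. An essential curve has a normal representative realizing its weight. This representative is determined by its \emph{normal coordinates}, which count its intersections with each edge. The parities of the coordinates form a cocycle Poincar\'e dual to the mod $2$ class of the curve.

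\begin{theorem}\label{thm:curves}
Suppose we are given a triangulation of a closed orientable surface with $n$ triangles, and normal multicurves whose coordinates are at most $W$. In time polynomial in $n$ and $\log W$ one can
\begin{enumerate}
\item count the components of a multicurve \textup{(Agol--Hass--Thurston~\cite{AHT})};
\item compute the geometric intersection number of two essential curves, and decide whether they are isotopic \textup{(Lackenby~\cite{Lackenby})}.
\end{enumerate}
\end{theorem}

\subsection{A polynomial bound on distance}
The next proof is a combinatorial form of the Cerf-theoretic proof of connectivity in~\cite{HT}. Recall that the span of the components of a multicurve in $H_1(\Sigma;\Z/2)$ has dimension $g$ minus the total genus of the complementary pieces.

\begin{proposition}\label{prop:diameter}
If $(T;\alpha,\beta)$ has size $n$, then $d(\alpha,\beta)\le n^3$.
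\end{proposition}

\begin{proof}
Let $\sigma$ be an ordering of the edges of $T$. Let $S_j$ be a regular neighborhood of the union of all vertices and the first $j$ edges, chosen to lie in the interior of $S_{j+1}$. The multicurve $M(\sigma)=\bigcup_j\partial S_j$ cuts $\Sigma$ into disks, annuli and pairs of pants. It therefore contains a cut system. By the exchange property for bases, any two cut systems in $M(\sigma)$ are joined by at most $g$ edges of type 0.

Suppose $\sigma'$ is obtained by transposing the edges in positions $j$ and $j+1$. Only $S_j$ changes, say to $S'_j$. Let $M$ be the union of the other boundaries. The region $R$ between $\partial S_{j-1}$ and $\partial S_{j+1}$ is a collar of $\partial S_{j-1}$ with two bands attached on one side. If all components of $R$ are planar, then $M$ contains a cut system, which lies in both $M(\sigma)$ and $M(\sigma')$.

Otherwise the two bands are attached to one circle with interlaced feet, and $R$ has total genus one. Then $M$ contains $g-1$ independent curves. A component of $\partial S_j$ running over the first band and a component of $\partial S'_j$ running over the second can be isotoped in $R$ to meet once. Adding either of them to the $g-1$ curves gives a cut system, and the two systems are joined by a type 1 edge.

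Finally, $M(\sigma)$ contains $\alpha$ up to isotopy if the edges of $\alpha$ come first in $\sigma$, and likewise for $\beta$. Two orderings differ by at most $\binom{3n/2}{2}$ adjacent transpositions. Thus
\[
d(\alpha,\beta)\le g+(g+1)\binom{3n/2}{2}\le n^3.\qedhere
\]
\end{proof}

\section{Redrawing arcs in a planar surface}\label{sec:planar}

In this section, $Y$ is a compact, connected, oriented planar surface. An \emph{arc} is properly embedded, and all endpoints in a collection of arcs are distinct. A collection is in \emph{general position} if its only multiple points are finitely many transverse double points, called \emph{crossings}. To \emph{redraw} an arc is to replace it by any arc with the same endpoints. Its homotopy class may change.

The first lemma is due to Schaefer and \v{S}tefankovi\v{c}~\cite{SS}. We include their argument, phrased with a branched cover, because we need the boundary to stay fixed.

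\begin{lemma}\label{lem:SS}
Any $m$ arcs in $Y$ can be redrawn in general position so that disjoint pairs remain disjoint and each arc contains fewer than $2^m$ crossings.
\end{lemma}

\begin{proof}
Among the redrawings in general position that keep the originally disjoint pairs disjoint, choose one with the fewest crossings. Suppose an arc $e$ contains at least $2^m$ crossings. For each initial segment of $e$, record the parity of its number of crossings with each other arc. By the pigeonhole principle, there is a subarc $w$ in the interior of $e$ that contains a crossing and meets every other arc an even number of times.

Take a thin rectangle with center line $w$, crossed from left to right by strands of the other arcs. Let $w'$ be a parallel copy of $w$ in this rectangle, on either the left or the right. Cap off $Y$ with disks to get a sphere $S$, and form the double cover of $S$ branched over the two endpoints of $w'$. This cover is again a sphere. Over $S\setminus w'$ it consists of two sheets, which we number $0$ and $1$.

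Lift every arc so that it starts in sheet $0$. It changes sheets an even number of times, so it also ends in sheet $0$. Remove the interiors of the capping disks from sheet $0$ only. We obtain a connected planar surface containing the lifted arcs, and its oriented boundary is identified with $\partial Y$. This identification extends to a homeomorphism onto $Y$, so the lifts give a new redrawing. A crossing survives exactly when its two strands lift to the same sheet, and no new crossings appear.

The arc $e$ misses $w'$ and so lifts to sheet $0$. A strand crossing the rectangle lies in opposite sheets on the two sides, and these sheets do not depend on which $w'$ was chosen. Hence each crossing on $w$ survives for exactly one of the two choices of $w'$. One choice therefore reduces the number of crossings, a contradiction.
\end{proof}

We now remove the dependence on the number of arcs.

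\begin{proposition}\label{prop:planar}
Suppose $Y$ has $b\ge3$ boundary components. Let $\A=\A_1\cup\cdots\cup\A_h$ be a finite collection of arcs, where the families $\A_j$ may overlap and each consists of pairwise disjoint arcs. Then $\A$ can be redrawn in general position so that the arcs in each $\A_j$ remain pairwise disjoint, and any two arcs of $\A$ cross at most $2^{3bh}$ times.
\end{proposition}

\begin{proof}
We first work with homotopy classes rel endpoints. An assignment of such a class to each member of $\A$ is \emph{admissible} if, for each $j$ separately, the classes assigned to $\A_j$ are represented by disjoint arcs. The given arcs define an admissible assignment. We modify it twice and then realize it.

\smallskip\noindent\textbf{Step 1. Cores and offsets.}
Give $Y$ a hyperbolic metric with geodesic boundary circles of length $1$. Call an arc \emph{inessential} if it cuts off a disk, and \emph{essential} otherwise. A lift of an essential arc $a$ to the universal cover joins two distinct boundary lines. Their common perpendicular projects to an arc $c(a)$, the \emph{core} of $a$, which is isotopic to $a$ when endpoints may slide. Disjoint arcs have equal or disjoint cores, and distinct cores have distinct endpoints. Since $Y$ contains at most $3b-6$ disjoint, pairwise non-isotopic essential arcs, the total number of cores is
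\[
m\le h(3b-6).
\]

Identify each oriented boundary line with $\R$. At an end of the lift of $a$, let $p$ be the endpoint and $f$ the foot of the common perpendicular. The \emph{offset} of this end is $p-f$. Thus $a$ is homotopic rel endpoints to a path
\begin{equation}\label{eq:core}
s_a\cdot c(a)\cdot t_a,
\end{equation}
where $s_a,t_a$ are paths in $\partial Y$ determined by the two offsets. The core and the offsets depend only on the homotopy class of $a$.

Consider two ends, on the same boundary circle, of essential arcs in the same family. Lift them to one boundary line with $p<p'<p+1$. The three lifted arcs ending at $p$, $p'$ and $p+1$ are disjoint, so the boundary lines they run to occur in the same order, possibly with repetition. Hence $f\le f'\le f+1$. It follows that the two offsets differ by less than $1$.

\smallskip\noindent\textbf{Step 2. Bounding the offsets.}
Fix a boundary circle, and consider the families that contain an essential arc with an end on it. Take the equivalence relation on these families generated by sharing such an arc. By Step 1, the offsets on this circle arising from one equivalence class lie in an interval of length less than $h$.

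A Dehn twist parallel to the circle adds the same number $\pm1$ to all offsets on it. It fixes the cores, the other offsets, and the classes of inessential arcs. For each equivalence class, apply to all its families a power of this twist that moves its offsets into $[-h,h]$. An arc lying in several families receives the same homotopy class from each, so the new assignment is well defined and admissible. After treating every circle, all offsets lie in $[-h,h]$.

\smallskip\noindent\textbf{Step 3. Redrawing the cores.}
Apply Lemma~\ref{lem:SS} to the $m$ cores, and write $c'$ for the new version of a core $c$. Assign to each essential arc $a$ the class of $s_a\cdot c(a)'\cdot t_a$. Leave the classes of inessential arcs unchanged.

To check admissibility, fix $j$. Let $N$ be a regular neighborhood of the union of $\partial Y$ and the cores of $\A_j$, and define $N'$ in the same way using the redrawn cores. Both sets of cores are disjoint and they have the same endpoints. Since $Y$ is oriented, there is a homeomorphism $N\to N'$ that fixes $\partial Y$ pointwise and takes each $c$ to $c'$.

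Take disjoint representatives of the classes assigned to $\A_j$ in Step 2. An ambient isotopy takes the essential ones to parallel copies of their cores, and we can undo its effect on $\partial Y$ within a collar. The disks cut off by the inessential arcs contain no essential arcs of $\A_j$, so the inessential arcs can be pushed into a thinner collar. We obtain disjoint representatives in $N$, with each essential arc running once along the band of its core. By uniqueness of offsets, each of these is homotopic to~\eqref{eq:core} within $N$. The images of these representatives in $N'$ are disjoint and lie in the new classes.

\smallskip\noindent\textbf{Step 4. Realizing the classes.}
Now give $Y$ a hyperbolic metric with strictly convex boundary, and represent every class by its geodesic rel endpoints. Two lifts cross at most once, and they cross only if their endpoints link. The geodesics therefore minimize all crossing and self-crossing numbers simultaneously. By admissibility they are arcs, and those in each family are disjoint. A small perturbation removes triple points.

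It remains to exhibit, for any two classes, representatives with few crossings. Draw an essential class parallel to its redrawn core, with a linear spiral in a boundary collar at each end. Two such spirals cross at most $2h+2$ times, by Step 2. So two essential classes have representatives that cross at most
\[
2^m+4(2h+2)\le 2^{h(3b-6)}+8h+8\le 2^{3bh}
\]
times. An inessential arc drawn close to the boundary crosses any other arc at most twice.
\end{proof}

\section{Paths of small weight}\label{sec:paths}

\subsection{Drawings}
We will record a path in the cut complex as a graph drawn on $\Sigma$, in which certain subgraphs must be embedded.

\begin{definition}
Let $\Gamma$ be a finite graph that is the union of subgraphs $H_0,\ldots,H_k$. A \emph{drawing} is a piecewise linear map $\phi\colon\Gamma\to\Sigma$ that embeds each $H_j$, and whose only multiple points are finitely many transverse double points between interiors of edges. These are its \emph{crossings}. Two drawings are \emph{similar} if they induce the same cyclic order on the half-edges at every vertex.
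\end{definition}

An embedded graph \emph{fills} $\Sigma$ if all its complementary regions are open disks.

\begin{lemma}\label{lem:rigid}
Let $\phi$ and $\psi$ be similar drawings. If $\phi(H_j)$ fills $\Sigma$, then there is an orientation-preserving homeomorphism $f$ of $\Sigma$ with $\psi=f\circ\phi$ on $H_j$.
\end{lemma}

\begin{proof}
Since the cyclic orders agree, $\psi\circ\phi^{-1}$ extends to an orientation-preserving homeomorphism between regular neighborhoods of $\phi(H_j)$ and $\psi(H_j)$. Suppose each has $r$ boundary circles. The complement of the first consists of $r$ disks. So the complement of the second has Euler characteristic $r$, and it has at most $r$ components, all with boundary. These components are therefore disks, and the homeomorphism extends over them.
\end{proof}

\begin{lemma}\label{lem:step}
Suppose $\Gamma$ has $V$ vertices, and put $K=2^{3(2g+V)(k+1)}$. Let $\phi$ be a drawing, and let $C$ be a subgraph that $\phi$ embeds as a cut system. For an edge $e$ outside $C$, let $x(e)$ be its number of crossings with $C$. Then there is a similar drawing, with the same numbers $x(e)$, in which any two edges $e,e'$ outside $C$ cross at most
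\[
K\,(x(e)+1)(x(e')+1)
\]
times.
\end{lemma}

\begin{proof}
Remove from $\Sigma$ a thin open regular neighborhood of the union of $\phi(C)$ and the images of all vertices. What remains is a connected planar surface $Y$ with between $2g$ and $2g+V$ boundary circles. Each edge $e$ outside $C$ meets $Y$ in $x(e)+1$ arcs, and every crossing between two such edges lies in $Y$.

The arcs coming from any one $H_j$ are pairwise disjoint. Apply Proposition~\ref{prop:planar} to these $k+1$ families, and leave the drawing unchanged outside $Y$. Each $H_j$ remains embedded, and neither the cyclic orders nor the numbers $x(e)$ change. Any two arcs now cross at most $K$ times.
\end{proof}

\subsection{The weight bound}

\begin{theorem}\label{thm:weight}
Let $(T;\alpha,\beta)$ be a diagram of size $n$, and let $\alpha=v_0,v_1,\ldots,v_k=\beta$ be cut systems with $k\ge1$ and $i(v_{j-1},v_j)\le g$ for all $j$. Then there are cut systems $\alpha=v'_0,v'_1,\ldots,v'_k=\beta$ such that
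\begin{enumerate}
\item for each $j$, some orientation-preserving homeomorphism of $\Sigma$ takes $(v_{j-1},v_j)$ to $(v'_{j-1},v'_j)$, and
\item every curve of every $v'_j$ has weight at most $2^{51nk^3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Represent all curves of the $v_j$ by geodesics for a hyperbolic metric. Since $\alpha$ and $\beta$ are tight, one ambient isotopy carries their geodesic representatives to their given positions in $T$~\cite[Lemma~2.9]{FM}. Apply this isotopy to all the curves. Then perturb those not in $\alpha$ or $\beta$ into general position with respect to $T$ and to each other. Isotopic curves are now equal, and non-isotopic curves meet minimally.

We next enlarge $X=v_{j-1}\cup v_j$ to a filling graph. Let $s\le g$ be its number of double points. The complementary regions of $X$ have total Euler characteristic $2-2g+s$, and there are at most $1+b_1(X)\le 1+2g+s$ of them. A region that is not a disk contains a non-separating arc, and cutting along it raises the Euler characteristic by one. So adding fewer than $4g$ disjoint arcs to $X$ produces a filling graph $G_j$. Choose these arcs in general position with respect to everything chosen so far. Then $G_j$ has at most $9g$ vertices, each of valence $3$ or $4$. Let $G_0$ be the $1$-skeleton of $T$.

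Form $\Gamma$ from the disjoint union of $G_0,\ldots,G_k$ by identifying all copies of each curve of the $v_j$, subdividing edges as needed. In particular, the copies of $\alpha$ and $\beta$ in $G_0$ take part in the identifications. Let $H_j\subset\Gamma$ be the image of $G_j$, and let $C_j\subset\Gamma$ be the subgraph corresponding to $v_j$. Then
\[
C_0\cup C_k\subset H_0,\qquad C_{j-1}\cup C_j\subset H_j\quad(1\le j\le k).
\]
The inclusions into $\Sigma$ define a drawing $\phi$ in which every $H_j$ fills. By Lemma~\ref{lem:rigid}, every drawing similar to $\phi$ embeds every $C_j$ as a cut system.

The vertices of $T$ have total valence $3n$ in $\Gamma$. There are at most $9gk$ other vertices, each of valence at most $4$. As $g\le n/4$, the numbers $V$ and $E$ of vertices and edges of $\Gamma$, and the constant $K$ of Lemma~\ref{lem:step}, satisfy
\begin{equation}\label{eq:sizes}
2g+V\le 4nk,\qquad E\le 6nk,\qquad K\le 2^{24nk^2}.
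\end{equation}
Put $Q=EK+1$. It is convenient to write $C_{-1}=H_0$, so that $C_{j-1}\cup C_j\subset H_j$ also for $j=0$.

\begin{claim}\label{claim:induct}
For each $j=k,k-1,\ldots,-1$, there is a drawing similar to $\phi$ in which every edge of $C_j\cup\cdots\cup C_k$ has at most $Q^{k-j}-1$ crossings with $C_j$.
\end{claim}

\begin{proof}
For $j=k$, take $\phi$. Given such a drawing for some $j\ge0$, apply Lemma~\ref{lem:step} with $C=C_j$. We check that the result works for $j-1$.

An edge of $C_{j-1}\cup C_j$ has no crossings with $C_{j-1}$, because $H_j$ is embedded. Let $e$ be any other edge of $C_j\cup\cdots\cup C_k$. Then $x(e)+1\le Q^{k-j}$. The edges of $C_{j-1}$ that lie in $C_j$ contribute at most $x(e)$ crossings with $e$. Each remaining edge $e'$ of $C_{j-1}$ has $x(e')=0$, again because $H_j$ is embedded, and so crosses $e$ at most $K(x(e)+1)$ times. The total is at most
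\[
x(e)+EK(x(e)+1)=Q\,(x(e)+1)-1\le Q^{k-j+1}-1.\qedhere
\]
\end{proof}

Let $\psi$ be the drawing given by Claim~\ref{claim:induct} for $j=-1$. By Lemma~\ref{lem:rigid}, after composing with a homeomorphism we may assume that $\psi=\phi$ on $H_0$. Put $v'_j=\psi(C_j)$. Since $C_0\cup C_k\subset H_0$, we have $v'_0=\alpha$ and $v'_k=\beta$. Lemma~\ref{lem:rigid} applied to $H_j$ gives~(1).

A curve of $\alpha$ or $\beta$ has weight at most $3n$, as one sees by pushing it to one side. Any other curve of $v'_j$ misses the vertices of $T$. It consists of at most $E$ edges and equally many vertices of $\Gamma$, and each of its edges has at most $Q^{k+1}-1$ crossings with the $1$-skeleton. Its weight is therefore at most $EQ^{k+1}$. By~\eqref{eq:sizes} and $n\ge8$ we have $E+1\le2^{nk}$ and $Q\le2^{25nk^2}$. Hence $EQ^{k+1}\le2^{51nk^3}$, which is~(2).
\end{proof}

\begin{remark}
Each step in Claim~\ref{claim:induct} redraws all edges outside $C_j$, including those of $T$, and may spoil the bounds from earlier steps. This does no harm. The step uses only crossings with $C_j$, which it preserves, and Lemma~\ref{lem:rigid} recovers the original diagram at the end.
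\end{remark}

\subsection{The algorithm}

\begin{theorem}\label{thm:alg}
Given a diagram $(T;\alpha,\beta)$, each of the following problems is in $\NP$.
\begin{enumerate}
\item Given a word in $\{0,1\}$, is it the sequence of edge types of a path from $\alpha$ to $\beta$?
\item Given $k$, is $d(\alpha,\beta)\le k$?
\item Given $k$, is $d_1(\alpha,\beta)\le k$?
\end{enumerate}
In particular, both distances, and paths realizing them, are computable.
\end{theorem}

\begin{proof}
Consider~(1), with a word of length $k$. If $k=0$, tightness reduces the problem to checking that $\alpha=\beta$. Let $k\ge1$. Homeomorphisms preserve adjacency and edge types. So if a path of the required kind exists, Theorem~\ref{thm:weight} gives one whose curves have normal coordinates at most $2^{51nk^3}$. The certificate lists these coordinates for the $g$ curves at each of the $k+1$ vertices. Its size is polynomial in $n$ and $k$.

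To verify it, check that each list of coordinates describes a connected normal curve. For each vertex, check by linear algebra on the parities that its $g$ curves are independent mod $2$, and check that their pairwise geometric intersection numbers vanish. Their geodesic representatives then form a cut system. Check that consecutive vertices share exactly $g-1$ isotopy classes, and that the two remaining curves have the prescribed intersection number. Finally, compare the first and last vertices with normal push-offs of $\alpha$ and $\beta$. All of this takes polynomial time by Theorem~\ref{thm:curves}.

For~(2) and~(3), Lemma~\ref{lem:compare} and Proposition~\ref{prop:diameter} show that a shortest path has length at most $2n^3$. Its word of edge types, together with the certificate above, is a certificate of polynomial size. Trying all words in order of length, and all certificates for each, finds a shortest path in time exponential in a polynomial in $n$.
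\end{proof}

\section{Hardness and trisection diagrams}\label{sec:hard}

\subsection{An exchange problem for spanning trees}
If $\alpha$ and $\beta$ differ in exactly $m$ curves, then $d(\alpha,\beta)\ge m$. We show that it is hard to decide whether equality holds. Along a path of length $m$, a curve of $\beta$ cannot appear while a curve of $\alpha$ that it crosses is still present. Castro, Islambouli, Miller and Tomova~\cite{CIMT} use this constraint on the order of the edges to destabilize trisections. We use it to encode a Boolean formula.

\begin{definition}
An \emph{exchange problem} consists of a graph $X$ whose edge set is the disjoint union of two spanning trees $A$ and $B$, together with a set of pairs $(a,b)\in A\times B$ called \emph{conflicts}. Each conflict is located at a common endpoint of $a$ and $b$. We require the conflicts at each vertex to form a forest on the set of edges incident to that vertex.

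A \emph{move} changes one spanning tree into another by deleting an edge $b\in B$ and adding an edge of $A$. It is allowed only if every edge in conflict with $b$ is already in the tree. The problem is \emph{solvable} if some sequence of moves turns $B$ into $A$.
\end{definition}

\begin{lemma}\label{lem:realize}
From an exchange problem with $|A|=m\ge1$ one can construct, in polynomial time, a diagram $(T;\alpha,\beta)$ such that $\alpha$ and $\beta$ bound disks in the same handlebody and the following hold. If the problem is solvable, then $\alpha$ and $\beta$ are joined by $m$ edges of type 0. If it is not, then $d(\alpha,\beta)>m$.
\end{lemma}

\begin{proof}
Thicken $X$ to an orientable handlebody with boundary $\Sigma_0$. Each edge has a meridian curve, which we call by the same name. The meridians cut $\Sigma_0$ into planar pieces, one for each vertex. A set of $m$ meridians is independent mod $2$ exactly when the remaining edges form a spanning tree.

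For each conflict $(a,b)$, join $a$ to $b$ by an arc in the piece where the conflict is located. Forests are planar, so these arcs can be chosen disjoint. Push a finger of $a$ along each arc until it just crosses $b$. Now conflicting curves meet in two points, and all other pairs are disjoint.

In every complementary region of these $2m$ curves, take a boundary connected sum of the handlebody with a solid torus. Let $\Sigma$ be the new boundary, and let $\Delta$ consist of one meridian from each solid torus. Put $\alpha=A\cup\Delta$ and $\beta=B\cup\Delta$. These are cut systems bounding disks in the enlarged handlebody. Every complementary region of $A\cup B$ in $\Sigma$ has positive genus, so no two curves of $A\cup B$ cobound a bigon or an annulus. The curves of $\Delta$ are homologically independent of the others. Hence $\alpha$ and $\beta$ are tight, they differ in exactly $m$ curves, and conflicting curves have intersection number $2$. The genus and the number of crossings are polynomial in $m$, so we can triangulate in polynomial time.

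Associate to a spanning tree the curves of $\Delta$ together with the curves of the edges \emph{outside} the tree. Then $B$ corresponds to $\alpha$ and $A$ to $\beta$. In a solution, each move introduces a curve of $B$ that is disjoint from all curves present, and preserves independence. So a solution gives a path of $m$ edges of type 0.

Conversely, a path of length at most $m$ from $\alpha$ to $\beta$ has length exactly $m$, and each of its edges replaces a curve $a\in A$ with a curve $b\in B$. Each of its vertices therefore corresponds to a spanning tree. The curve $b$ is disjoint from the curves that stay, and $i(a,b)\le1$. So $b$ conflicts with no curve that was present before this edge, and the corresponding move is allowed.
\end{proof}

\begin{proposition}\label{prop:sat}
Deciding whether an exchange problem is solvable is $\NP$-hard.
\end{proposition}

\begin{proof}
We reduce from $3$-SAT~\cite{GJ}. Given a formula, build $X$ from the following gadgets. They share one vertex $O$ and are otherwise disjoint. Edges named $a$ belong to $A$, and edges named $b$ belong to $B$.
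\begin{itemize}
\item For each variable $x$, take new vertices $P,Q,W$ and edges
\[
a_x^+=OP,\quad a_x^-=OQ,\quad a_x=WQ,\qquad b_x=OW,\quad b'_x=PQ,\quad b''_x=OQ.
\]
There is a conflict $(a_x,b'_x)$ at $Q$. We call $a_x^+$ and $a_x^-$ the edges of the literals $x$ and $\neg x$.
\item For each clause $C$, take new vertices $P_i,W_i$ for $i=1,2,3$, put $P_0=O$, and take edges
\[
a_{C,i}=W_iP_i,\quad a'_{C,i}=OP_i,\qquad b_{C,i}=OW_i,\quad b'_{C,i}=P_{i-1}P_i.
\]
There is a conflict $(a_{C,i},b'_{C,i})$ at $P_i$.
\item Take one more vertex, joined to $O$ by two edges $a_*$ and $b_*$.
\end{itemize}
There are three kinds of conflict at $O$. The edge of the $i$th literal of $C$ conflicts with $b_{C,i}$, every $a'_{C,3}$ conflicts with $b_*$, and $a_*$ conflicts with every $b_x$. These conflicts form a disjoint union of stars. Both $A$ and $B$ restrict to spanning trees of each gadget, so we have an exchange problem. Since the gadgets meet only in $O$, every move takes place within one gadget.

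\smallskip
Suppose first that the formula has a satisfying assignment. Make the following moves, in order.
\begin{enumerate}
\item For each $x$, replace $b''_x$ with the edge of whichever of $x,\neg x$ is true.
\item For each $C$, choose $i$ so that its $i$th literal is true. Replace $b_{C,i}$ with $a_{C,i}$, and then $b'_{C,i}$ with $a'_{C,3}$.
\item Replace $b_*$ with $a_*$.
\item For each $x$, replace $b_x$ with $a_x$, and then $b'_x$ with the edge of the false literal.
\item Replace each remaining $b_{C,i}$ with $a_{C,i}$.
\end{enumerate}
Each of these is allowed and produces a spanning tree. Afterwards the tree contains every edge of $A$ that occurs in a conflict. The exchange property for spanning trees now completes it to $A$.

\smallskip
Conversely, suppose there is a solution. Consider the tree $\tau$ just before the move that replaces $b_*$ with $a_*$. Since $a_*\notin\tau$, every $b_x$ is still in $\tau$.

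We claim that $\tau$ does not contain both $a_x^+$ and $a_x^-$. If it did, then $b'_x\notin\tau$, because these three edges form a cycle. So $b'_x$ has been deleted, which forces $a_x\in\tau$. But then $\tau$ contains the cycle formed by $b_x$, $a_x$ and $a_x^-$, a contradiction. There is thus an assignment making true every literal whose edge is in $\tau$.

Let $C$ be a clause. The move deleting $b_*$ is allowed, so $a'_{C,3}\in\tau$, and some move has already been made in the gadget of $C$. The first such move cannot delete $b'_{C,i}$, since $a_{C,i}$ is not yet in the tree. It therefore deletes some $b_{C,i}$. Hence the edge of the $i$th literal of $C$ is in $\tau$, and $C$ is satisfied.
\end{proof}

\begin{theorem}\label{thm:hard}
Deciding whether $d(\alpha,\beta)\le k$ is $\NP$-complete. It is $\NP$-hard already when $\alpha$ and $\beta$ bound disks in the same handlebody.
\end{theorem}

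\begin{proof}
Membership in $\NP$ is part of Theorem~\ref{thm:alg}. Hardness follows from Proposition~\ref{prop:sat} and Lemma~\ref{lem:realize}, with $k=m$.
\end{proof}

\subsection{The length of a trisection diagram}
A \emph{trisection diagram}~\cite{GK} is a triple of cut systems $\D=(\alpha,\beta,\gamma)$ on $\Sigma$, any two of which form a Heegaard diagram of a connected sum of copies of $S^1\times S^2$. We allow the empty sum $S^3$.

\begin{definition}\label{def:L}
Let $(\alpha,\beta)$ be a Heegaard diagram of $\#^r(S^1\times S^2)$. Let $\lambda(\alpha,\beta)$ be the least value of $p+q$ for which there is a path from $\alpha$ to $\beta$ consisting of $p$ edges of type 0, then $g-r$ edges of type 1, then $q$ edges of type 0. The \emph{length} of a trisection diagram is
\[
\LL(\D)=\lambda(\alpha,\beta)+\lambda(\beta,\gamma)+\lambda(\gamma,\alpha).
\]
\end{definition}

Such paths exist, because Waldhausen's theorem~\cite{Waldhausen} allows each pair to be made standard by handleslides. The minimum of $\LL(\D)$ over all trisection diagrams of a closed $4$-manifold is its Kirby--Thompson invariant~\cite{KT}, in the formulation given in~\cite{CIMT}. The next statement concerns one diagram, not that minimum.

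\begin{corollary}\label{cor:tri}
The length $\LL(\D)$ of a trisection diagram is computable, and computing it is $\NP$-hard.
\end{corollary}

\begin{proof}
For each pair of cut systems, $g-r$ is the rank of their algebraic intersection matrix. Use Theorem~\ref{thm:alg}(1) to test the words $0^p1^{g-r}0^q$ in order of increasing $p+q$. Some test succeeds, and the first success gives $\lambda$.

For hardness, take $\alpha$ and $\beta$ from Lemma~\ref{lem:realize}. They bound disks in the same handlebody, so $\D=(\alpha,\beta,\beta)$ is a trisection diagram with $r=g$ for each pair. Thus $\LL(\D)$ is twice the length of a shortest type 0 path from $\alpha$ to $\beta$. It equals $2m$ exactly when the exchange problem is solvable.
\end{proof}

Our results have three limitations. The reduction uses surfaces of unbounded genus. It also relies on edges of type 0, so it says nothing about the difficulty of computing $d_1$. Finally, the certificates in Theorem~\ref{thm:alg} are polynomial in the number of crossings of the input, which may be exponentially larger than its description by normal coordinates.

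\begin{question}
For fixed genus, can $d(\alpha,\beta)$ be computed in time polynomial in the number of digits of the normal coordinates of $\alpha$ and $\beta$? When the genus varies, is computing $d_1(\alpha,\beta)$ $\NP$-hard?
\end{question}

\end{document}
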